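\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\mcL}{\mathcal L}
\newcommand{\mcA}{\mathcal A}
\newcommand{\mcP}{\mathcal P}
\newcommand{\mcZ}{\mathcal Z}

\begin{document}

\begin{abstract}
We determine the regularity of the free boundary near regular points in the obstacle problem for the Kolmogorov operator $\mcL=\Delta_v-\partial_t-v\cdot\nabla_x$ on $\R^{1+2n}$.

We first prove that the regular part of the free boundary is a $C^\infty$ hypersurface in all of the variables $(t,x,v)$. This holds in every dimension, for smooth variable coefficients and right-hand sides, and without monotonicity assumptions. Earlier results gave $C^{1,\beta}$ regularity in the kinetic distance and, for $n=1$ under a cone condition, Euclidean $C^{1,\gamma}$ regularity.

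We then find the exact Gevrey class for the operator $\mcL$. For analytic right-hand sides, the regular free boundary has Gevrey index $2$ when $n=1$ and $3$ when $n\ge2$. Examples show that neither index can be lowered.
\end{abstract}

\title{Smoothness and Optimal Gevrey Regularity of the Free Boundary in the Obstacle Problem for the Kolmogorov Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\subsection{Background}
Write $z=(t,x,v)\in\R\times\R^n\times\R^n$ and $Y=\partial_t+v\cdot\nabla_x$. We consider the Kolmogorov operator $\mcL=\Delta_v-Y$ and, more generally, the operators
$$\mcA=a(z):D_v^2+b(z)\cdot\nabla_v+c(z)-Y,$$
where $a,b,c$ are smooth and $a$ is symmetric and positive definite. The price of an American option on an average solves an obstacle problem for such an operator \cite{DPP,FNPP}. If the obstacle $\psi$ is smooth and $F=-\mcA\psi>0$, then the height $u$ of the solution above the obstacle satisfies
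\begin{equation}\label{eq:problem}
\mcA u=F\chi_{\{u>0\}},\qquad u\ge0.
\end{equation}
Throughout, $F$ is smooth and positive, and a solution is a continuous function satisfying \eqref{eq:problem} in the sense of distributions. We call $(a,b,c,F)$ the \emph{data}. The \emph{model problem} is the case $\mcA=\mcL$, $F\equiv1$. The free boundary $\Gamma_u$ is the boundary of $\Omega_u=\{u>0\}$ relative to the domain of $u$.

Bowman \cite{Bow} proved the first regularity theorem for $\Gamma_u$: in the model problem, it is a $C^{0,1/2}_{t,x}\cap C^{0,1}_v$ graph near points where the contact set is thick. The purpose of this paper is to find the optimal regularity near such points.

\subsection{Main Results}
The Galilean product, the kinetic dilations and the kinetic norm are
$$z_0\circ z=(t_0+t,\,x_0+x+tv_0,\,v_0+v),\qquad S_rz=(r^2t,r^3x,rv),\qquad \|z\|=\max\{|t|^{1/2},|x|^{1/3},|v|\}.$$
Set $Q_r=\{\|z\|<r,\ t\le0\}$ and $Q_r(z_0)=z_0\circ Q_r$. A \emph{blow-up} of $u$ at $z_0\in\Gamma_u$ is a locally uniform limit on $\{t\le0\}$ of the rescalings
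$$u_r^{z_0}(z)=r^{-2}u(z_0\circ S_rz)$$
along a sequence $r\to0$. The point $z_0$ is \emph{regular} if some blow-up is a half-space solution $\frac12(e\cdot v)_+^2$ with $e\ne0$. For the model problem this is the definition in \cite{Bow}.

\begin{thm}\label{thm:smooth}
Let $u$ solve \eqref{eq:problem} in an open set, and let $z_0\in\Gamma_u$ be regular. After the same rotation of $x$ and $v$, there is a neighborhood of $z_0$ in which
$$\Omega_u=\{v_n>f(t,x,v')\},\qquad f\in C^\infty.$$
In this neighborhood every free boundary point is regular, and $u|_{\Omega_u}$ is $C^\infty$ up to $\Gamma_u$.
\end{thm}

Regular points can be detected at a single scale. Following \cite{Bow}, let
$$\delta_r(u,z_0)=\frac1r\sup_{x\in B_{r^3}(x_0-r^2v_0)}\operatorname{m.d.}\{v\in B_r(v_0): u(t_0-r^2,x,v)=0\},$$
where $\operatorname{m.d.}E$ is the least width of a slab containing $E$. We call the data \emph{normalized} if they are smooth on $\overline{Q_1}$ and $\|(a-I,b,c,F-1)\|_{C^2(Q_1)}\le\frac12$. This can be arranged near any point (Section \ref{sec:kinetic}).

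\begin{thm}\label{thm:thick}
Let $u\le M$ solve \eqref{eq:problem} in $Q_1$ with normalized data, and let $z_0\in\Gamma_u\cap Q_{1/2}$.
\begin{enumerate}
\item[(a)] Either $z_0$ is regular, or every blow-up at $z_0$ is a polynomial $mt+Av\cdot v$.
\item[(b)] For every $\sigma>0$ there is $\kappa=\kappa(n,M,\sigma)>0$ such that, if $\delta_{r_0}(u,z_0)\ge\sigma$ for one $r_0\le\kappa$, then $\Gamma_u\cap Q_{\kappa r_0}(z_0)$ is a $C^\infty$ hypersurface consisting of regular points.
\end{enumerate}
\end{thm}

It remains to decide how far beyond $C^\infty$ one can go. A smooth function $g$ belongs to the Gevrey class $G^s$, $s\ge1$, if on each compact set $|\partial^\alpha g|\le C^{|\alpha|+1}(|\alpha|!)^s$ for some $C$ and all $\alpha$. Thus $G^1$ is the analytic class.

\begin{thm}\label{thm:gevrey}
Let $\mcA=\mcL$. Put $s_1=2$, and $s_n=3$ for $n\ge2$.
\begin{enumerate}
\item[(a)] If $F\in G^s$ for some $s\ge s_n$, then the function $f$ of Theorem \ref{thm:smooth} belongs to $G^s$. In particular, $f\in G^{s_n}$ when $F$ is analytic.
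\item[(b)] For each $n$, the model problem has a solution with a regular point near which the free boundary is not of class $G^s$ for any $s<s_n$.
\end{enumerate}
\end{thm}

Solutions of $\mcL h=0$ are $G^2$ in the interior in every dimension (Lemma \ref{lem:interiorG}), so the index $3$ is a boundary effect.

The usual route to higher regularity passes through quotients of derivatives of $u$, and it is obstructed here because $\partial_{v_i}$ and $Y$ do not commute with $\mcL$. To prove Theorem \ref{thm:smooth} we instead compare $u$ itself with functions $\frac12p_+^2$, where $p$ is a polynomial of arbitrarily high degree. The absolute value of the difference is almost a subsolution, so a barrier gives compactness. The linearized problem is the Dirichlet problem in $\{v_n>0\}$, which has enough symmetries to be treated by difference quotients. This yields expansions of every order at every nearby free boundary point, without a boundary Harnack principle or Schauder estimates in curved domains. For Theorem \ref{thm:gevrey}(a) we pass to Legendre variables, where the only linear boundary estimate required is a kinetic Lipschitz bound. Part (b) follows from explicit barriers.

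\subsection{Background on Kinetic Equations}\label{sec:kinetic}
The function $u_r^{z_0}$ solves \eqref{eq:problem} with data $(a,rb,r^2c,F)(z_0\circ S_r\,\cdot\,)$. Normalized data remain normalized when $r\le\frac12$ and $Q_r(z_0)\subset Q_1$, and under dilations about the origin with $r\le1$. The substitutions $(x,v)\mapsto(Tx,Tv)$, with $T$ invertible, preserve $Y$. Using these and multiplying $u$ by a constant, we can arrange that $a(z_0)=I$ and $F(z_0)=1$. The rescaled data then converge smoothly to $(I,0,0,1)$ as $r\to0$.

We use the following standard interior estimates. The first assertion is the $L^p$ theory together with the kinetic Morrey embedding \cite{RS,PR,DPP}. The second is the Schauder theory \cite{IM,Loh}.

\begin{thm}\label{thm:interior}
Let the data be normalized, and let $h$ be continuous in $Q_1$, with $h$ and $\mcA h$ bounded. Then $D_v^2h,Yh\in L^p_{\rm loc}$ for all $p<\infty$, and
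\begin{equation}\label{eq:intlip}
|h(z)-h(0)|\le C(n)\|z\|\big(\|h\|_{L^\infty}+\|\mcA h\|_{L^\infty}\big)\qquad\text{for }z\in Q_1.
\end{equation}
If $\mcA h$ is smooth, then so is $h$. Each derivative of $h$ at the origin is then bounded in terms of $\|h\|_{L^\infty}$ and the suprema of finitely many derivatives of $a,b,c$ and $\mcA h$.
\end{thm}

Applied at every point, \eqref{eq:intlip} gives a local Euclidean $C^{1/3}$ estimate. Also, $\nabla_vu$, $D_v^2u$ and $Yu$ vanish almost everywhere on $\{u=0\}$ whenever $\mcA u$ is bounded. Hence \eqref{eq:problem} is equivalent to the conditions $u\ge0$, $0\le\mcA u\le F$, and $\mcA u=F$ in $\Omega_u$. It follows that locally uniform limits of solutions, with data converging in $C^2$, are solutions.

Finally, let $\mcA_0=\mcA-c$. Continuous distributional subsolutions of $\mcA_0$ are viscosity subsolutions \cite{Ish}, and so they obey the maximum principle. That is, if $D$ is relatively open in a cylinder, $w\in C(\overline D)$, $\mcA_0w\ge0$ in $D$, and $w\le0$ on $\overline D\setminus D$, then $w\le0$ in $D$.

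\subsection{Historical Results and Future Directions}
Existence of solutions was proved in \cite{DPP}. Frentz, Nystr\"om, Pascucci and Polidoro \cite{FNPP} proved quadratic growth: under the hypotheses of Theorem \ref{thm:thick},
\begin{equation}\label{eq:growth}
\sup_{Q_r(z_0)}u\le C(n,M)r^2\qquad\text{for }r\le\tfrac14.
\end{equation}
For the model problem, Bowman \cite[Theorem 1.1]{Bow} obtained the estimate
\begin{equation}\label{eq:bowman}
\|\nabla_xu\|_{L^\infty(Q_{1/2})}\le C(n)\big(1+\|u\|_{L^\infty(Q_1)}\big).
\end{equation}
He used it to reduce the study of blow-ups to the parabolic theory of Caffarelli, Petrosyan and Shahgholian \cite{CPS}. He proved the dichotomy in Theorem \ref{thm:thick}(a) for that problem, and a version of part (b) with $C^{0,1/2}_{t,x}\cap C^{0,1}_v$ in place of $C^\infty$. We use \eqref{eq:growth} and \eqref{eq:bowman} only for Theorem \ref{thm:thick}.

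Two recent papers go further. Nystr\"om \cite{Nys} proved that regular free boundaries in the model problem are $C^{1,\beta}$ with respect to the kinetic distance, for some $\beta\in(0,1)$. This does not give differentiability in $t$ or $x$. Jeon, Kim and Oh \cite[Theorem 1.1]{JKO} treated $n=1$ with variable coefficients, under the cone condition $|u_t|+|u_x|\le Cu_v$. They showed that every free boundary point is then regular and that $\Gamma_u$ is a Euclidean $C^{1,\gamma}$ graph. They left open whether this graph is $C^\infty$, and whether Euclidean differentiability can fail without the cone condition. Theorem \ref{thm:smooth} answers the first question, and answers the second at all regular points. The hypotheses of their theorem are verified in \cite{JKO} for the American fixed-strike Asian option. Consequently the exercise boundary of \cite[Corollary 1.2]{JKO} is $C^\infty$.

Our methods have several antecedents. Improvement of flatness by compactness is in the spirit of De Silva \cite{DeS}; for obstacle problems see Lindgren and Monneau \cite{LM} and Savin and Yu \cite{SY}. Iteration with approximating polynomials of high degree appears in De Silva and Savin \cite{DS}. The Legendre transform is that of Kinderlehrer and Nirenberg \cite{KN1}, and the index $2$ is familiar from their work on parabolic problems \cite{KN2}. Weighted majorants for nonlinear equations are classical \cite{Fr1}, and interior Gevrey estimates for kinetic equations may be found in \cite{CLX}.

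We do not address the structure of the singular set, analyticity of $f$ in $v'$ alone, or Gevrey regularity for variable coefficients.

\subsection{Notation}
\begin{itemize}
\item $v=(v',v_n)$, $x=(x',x_n)$, and $\xi=(t,x,v')\in\R^{2n}$.
\item The kinetic degree of $t^ix^\beta v^\gamma$ is $2i+3|\beta|+|\gamma|$. The space of polynomials of kinetic degree at most $k$ is $\mcP_k$.
\item $\varphi(z)=|v|^2+|x|^2-t$. On $Q_1$ we have $\varphi\ge0$ and, for normalized data, $|\mcA_0\varphi|\le C(n)$. On $\overline{Q_1}\setminus Q_1$ we have $\varphi\ge1$.
\item The spaces $C^k$ are Euclidean and refer to all variables.
\end{itemize}

\subsection{Outline of the Paper}
Section \ref{sec:linear} contains the barrier arguments and the linear theory. In Section \ref{sec:flat} we prove an improvement of flatness of arbitrary order, and in Section \ref{sec:smooth} we deduce Theorems \ref{thm:smooth} and \ref{thm:thick}. The two parts of Theorem \ref{thm:gevrey} are proved in Sections \ref{sec:gevrey} and \ref{sec:sharp}.

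\section{Nondegeneracy and Boundary Estimates}\label{sec:linear}
The data are normalized in this section and the next. We begin with nondegeneracy, using the barrier of \cite[Section 3]{Bow}.

\begin{lem}\label{lem:nondeg}
Let $u$ solve \eqref{eq:problem} in $Q_1$. There is $\kappa_0=\kappa_0(n)>0$ such that $\sup_{Q_r(z_1)}u\ge\kappa_0r^2$ whenever $z_1\in\overline{\Omega_u}$, $r\le\frac12$ and $\overline{Q_r(z_1)}\subset Q_1$. Consequently, if $\frac14\le|e|\le4$ and $|u-\frac12(e\cdot v)_+^2|\le\eps$ in $Q_1$ with $\eps>0$ small, then in $Q_{3/4}$
\begin{equation}\label{eq:trap}
u>0\ \text{ where }e\cdot v\ge C\sqrt\eps,\qquad u=0\ \text{ where }e\cdot v\le-C\sqrt\eps .
\end{equation}
\end{lem}
\begin{proof}
By continuity we may assume $u(z_1)>0$, and by rescaling that $z_1=0$ and $r=1$. Suppose $u\le\kappa_0$ in $Q_1$. If $\kappa_0$ is small, then $\mcA_0(u-\kappa_0\varphi)\ge\frac12-C\kappa_0\ge0$ in $\Omega_u$. Since $u-\kappa_0\varphi\le0$ on $\overline{\Omega_u}\setminus\Omega_u$, the maximum principle gives $u(0)\le0$, a contradiction.

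The first part of \eqref{eq:trap} is immediate. If $z_1\in Q_{3/4}$ and $e\cdot v_1\le-4r$, then $u\le\eps$ in $Q_r(z_1)$. Taking $\kappa_0r^2=2\eps$ shows that $u(z_1)=0$.
\end{proof}

In the next two lemmas $d\in C^2(\overline{Q_1})$ satisfies $|\nabla_vd|\ge1/K$ and $|Dd|+|D^2d|\le K$. Constants depend only on $n$ and $K$.

\begin{lem}\label{lem:barrier}
Let $w\in C(Q_1)$ satisfy $0\le w\le1$, $w=0$ on $\{d\le0\}$, and $\mcA w\ge-1$ in $\{w>0\}$. Then $w\le Cd_+$ in $Q_{3/4}$.
\end{lem}
\begin{proof}
It suffices to consider $z_1\in Q_{3/4}$ with $w(z_1)>0$ and $d(z_1)<1$. On $D=Q_{1/8}(z_1)\cap\{w>0\}$ we have $0<d\le C$. Set
$$\phi(z)=\varphi\big(S_8(z_1^{-1}\circ z)\big)+A\big(1-e^{-Bd(z)}\big).$$
Since $\mcA_0(1-e^{-Bd})=e^{-Bd}(B\mcA_0d-B^2a\nabla_vd\cdot\nabla_vd)$, we can choose $B$ and then $A$ so that $\mcA_0\phi\le-2\le\mcA_0w$ in $D$. Moreover $w\le\phi$ on $\overline D\setminus D$. Hence $w(z_1)\le\phi(z_1)\le ABd(z_1)$.
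\end{proof}

\begin{lem}\label{lem:lip}
Let $h\in C(Q_1)$ vanish on $\{d\le0\}$. Then
$$|h(z)-h(0)|\le C\|z\|\big(\|h\|_{L^\infty(Q_1)}+\|\mcA h\|_{L^\infty(\{d>0\})}\big)\qquad\text{for }z\in Q_1.$$
\end{lem}
\begin{proof}
We may assume the parenthesis equals $1$. Put $\delta=\min\{d(0)_+,1\}$. Lemma \ref{lem:barrier}, applied to $|h|$, gives $|h(z)|\le C(\delta+\|z\|)$ in $Q_1$. Choose $\kappa=\kappa(n,K)\le\frac12$ with $Q_{\kappa\delta}\subset\{d>0\}$. If $\|z\|\ge\kappa\delta$, the claim follows from the bound just obtained. Otherwise it follows from \eqref{eq:intlip}, rescaled to $Q_{\kappa\delta}$, where $|h|\le C\delta$.
\end{proof}

For constant coefficients and a flat boundary, the symmetries of the problem upgrade this to smoothness.

\begin{lem}\label{lem:half}
Let $\overline\mcL=\bar a:D_v^2-Y$, where $\bar a$ is constant and $|\bar a-I|\le\frac12$, and let $g\in C^\infty(\overline{Q_1})$. Suppose that $h\in C(Q_1)$ is bounded, vanishes on $\{v_n\le0\}$, and solves $\overline\mcL h=g$ in $\{v_n>0\}$. Then each derivative of $h$ is bounded in $Q_{1/2}\cap\{v_n>0\}$, in terms of $n$, its order, $\|h\|_{L^\infty}$, and finitely many derivatives of $g$.
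\end{lem}
\begin{proof}
All estimates below are made on successively smaller cylinders. Lemma \ref{lem:lip}, applied at every point, bounds $\nabla_vh$ and the $C^{1/3}$ norm of $h$.

Let $T_\tau$ be left translation by $(\tau,0,0)$, by $(0,\tau e_i,0)$ with $i\le n$, or by $(0,0,\tau e_i)$ with $i<n$. These maps commute with $\overline\mcL$ and preserve $v_n$. Thus, for $\tau<0$ and $\beta\le1$, the quotient $(h\circ T_\tau-h)/|\tau|^\beta$ vanishes on $\{v_n\le0\}$ and solves the equation with a bounded right-hand side. If the quotients are uniformly bounded, they are therefore uniformly bounded in $C^{3/10}$. We apply this with $\beta=\frac3{10},\frac6{10},\frac9{10}$, using the lemma on incremental quotients \cite[Lemma 5.6]{CC} each time. It follows that $h$ is Lipschitz along the orbits of $T_\tau$.

The quotients with $\beta=1$ are then equicontinuous. Hence, if $\mathcal X$ is the generator of $T_\tau$, the function $\mathcal Xh$ satisfies the hypotheses of the lemma with right-hand side $\mathcal Xg$. We can therefore iterate. The generators are $\partial_t$, $\partial_{x_i}$, and $t\partial_{x_i}+\partial_{v_i}$ for $i<n$. So $\partial_\xi^\alpha h$ and $\partial_{v_n}\partial_\xi^\alpha h$ are bounded for every $\alpha$. Solving the equation for $\partial_{v_n}^2h$ and differentiating bounds the remaining derivatives.
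\end{proof}

\section{Improvement of Flatness}\label{sec:flat}
For a nonzero polynomial $p$ we have $\mcA(\frac12p_+^2)=\mcA(\frac12p^2)\chi_{\{p>0\}}$. Thus $\frac12p_+^2$ solves an obstacle problem with right-hand side $\mcA(\frac12p^2)$. We measure the errors in the solution and in the equation together, by
$$E(p,r)=r^{-2}\big\|u-\tfrac12p_+^2\big\|_{L^\infty(Q_r)}+\big\|F-\mcA(\tfrac12p^2)\big\|_{L^\infty(Q_r)}.$$
The quantity $E(p,r)$ equals the quantity $E(r^{-1}p\circ S_r,1)$ formed with $u^0_r$ and the rescaled data.

\begin{lem}\label{lem:step}
For each $k\ge1$ there are $\rho\in(0,\frac14)$, $\eta>0$ and $C$, depending only on $n$ and $k$, with the following property. Let $u$ solve \eqref{eq:problem} in $Q_1$. Let $0<\eps\le\eta$, $p\in\mcP_k$ and $\frac14\le|e|\le4$, and assume that
\begin{enumerate}
\item[(i)] $\|p-e\cdot v\|_{L^\infty(Q_1)}+\|(a-a(0),b,c)\|_{C^2(Q_1)}\le\eta$;
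\item[(ii)] each entry of $a,b,c,F$ is within $\eta\eps$ of an element of $\mcP_{k-1}$ in $L^\infty(Q_1)$;
\item[(iii)] $E(p,1)\le\eps$.
\end{enumerate}
Then there is $q\in\mcP_k$ with $\|q\|_{L^\infty(Q_1)}\le C$ and $E(p+\eps q,\rho)\le\rho^{k-1/2}\eps$.
\end{lem}
\begin{proof}
The constants $C$ and $\rho$ are fixed below. Suppose that the conclusion fails for sequences $u_j,\mcA_j,F_j,p_j$ and $\eps_j\le\eta_j\to0$. Along a subsequence, $p_j\to\ell:=e\cdot v$ with $\frac14\le|e|\le4$. We may also assume that the coefficients of $\mcA_j$ converge in $C^2$ to those of an operator $\overline\mcL=\bar a:D_v^2-Y$. Put
$$U_j=\tfrac12(p_j)_+^2,\qquad N_j=\mcA_j(\tfrac12p_j^2),\qquad h_j=\frac{u_j-U_j}{\eps_j},\qquad g_j=\frac{F_j-N_j}{\eps_j}.$$
Then $|h_j|,|g_j|\le1$, and so $N_j\ge0$ for large $j$. By (ii), $g_j$ is within $C\eta_j$ of $\mcP_{3k}$. Hence a subsequence converges uniformly to some $g\in\mcP_{3k}$ with $|g|\le1$ in $Q_1$.

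By \eqref{eq:trap} there are $\delta_j\to0$ such that, in $Q_{3/4}$, both $u_j$ and $U_j$ vanish on $\{\ell\le-\delta_j\}$ and both are positive on $\{\ell\ge\delta_j\}$. On the open set $\{u_j>U_j\}$ we have
$$\mcA_j(u_j-U_j)=F_j-N_j\chi_{\{p_j>0\}}\ge F_j-N_j\ge-\eps_j.$$
On $\{U_j>u_j\}$ we have $\mcA_j(U_j-u_j)=N_j-F_j\chi_{\{u_j>0\}}\ge-\eps_j$. Thus $\mcA_j|h_j|\ge-1$ in $\{h_j\ne0\}$. Lemma \ref{lem:barrier}, rescaled to $Q_{3/4}$, gives
$$|h_j|\le C(\ell+\delta_j)_+\qquad\text{in }Q_{1/2}.$$
In $\{\ell>\delta_j\}$ we have $\mcA_jh_j=g_j$, so \eqref{eq:intlip} gives equicontinuity away from $\{\ell=0\}$. Together these facts show that a subsequence of $h_j$ converges uniformly in $Q_{1/2}$. The limit $h$ is continuous, vanishes on $\{\ell\le0\}$, and solves $\overline\mcL h=g$ in $\{\ell>0\}$.

By Lemma \ref{lem:half}, after a rotation and a dilation, $h$ is smooth in $Q_{1/4}\cap\{\ell\ge0\}$ with bounds depending only on $n$ and $k$. Its Taylor polynomial of kinetic degree $k+1$ at the origin vanishes on $\{\ell=0\}$. It therefore equals $\ell q$ for some $q\in\mcP_k$ with $\|q\|_{L^\infty(Q_1)}\le C(n,k)$. The operator $\overline\mcL$ lowers kinetic degree by exactly two, so the polynomial $g-\overline\mcL(\ell q)$ has no terms of degree less than $k$. Hence, in $Q_{1/4}$,
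$$|h-\ell_+q|\le C\|z\|^{k+2},\qquad|g-\overline\mcL(\ell q)|\le C\|z\|^k.$$
On the other hand, uniformly in $Q_1$,
\begin{align*}
\eps_j^{-1}\big[\tfrac12(p_j+\eps_jq)_+^2-U_j\big]&=q\int_0^1(p_j+\tau\eps_jq)_+\,d\tau\longrightarrow\ell_+q,\\
\eps_j^{-1}\big[\mcA_j\big(\tfrac12(p_j+\eps_jq)^2\big)-N_j\big]&=\mcA_j(p_jq)+\tfrac{\eps_j}2\mcA_j(q^2)\longrightarrow\overline\mcL(\ell q).
\end{align*}
Therefore $\limsup_j\eps_j^{-1}E(p_j+\eps_jq,\rho)\le C_1\rho^k$, with $C_1=C_1(n,k)$. Fixing $\rho$ so that $C_1\rho^{1/2}\le\frac12$ gives a contradiction.
\end{proof}

We now iterate the lemma. The constant term of $p$ grows under rescaling, and we control it with the assumption that the origin is a free boundary point.

\begin{prop}\label{prop:iterate}
For each $k\ge1$ there are $\eps_k>0$ and $C$, depending only on $n$ and $k$, with the following property. Let $u$ solve \eqref{eq:problem} in $Q_1$ with $0\in\Gamma_u$. Let $\frac12\le|e|\le2$ and $0<\eps\le\eps_k$, and assume that
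$$E(e\cdot v,1)\le\eps,\qquad\|(a-a(0),b,c,F-F(0))\|_{C^{k+1}(Q_1)}\le\eps^2.$$
Then there is $p\in\mcP_k$ with $p(0)=0$ and $\|p-e\cdot v\|_{L^\infty(Q_1)}\le C\eps$, such that
$$E(p,r)\le C\eps r^{k-1/2}\qquad\text{for }0<r\le1.$$
\end{prop}
\begin{proof}
Let $r_i=\rho^i$ and $\mu_i=\eps r_i^{k-1/2}$. Starting from $p_0=e\cdot v$, we construct $p_i\in\mcP_k$ such that
\begin{equation}\label{eq:induct}
E(p_i,r_i)\le\mu_i,\qquad\|p_{i+1}-p_i\|_{L^\infty(Q_{r_i})}\le Cr_i\mu_i.
\end{equation}
The second bound shows that the coefficients of degree $m\le k$ in $p_{i+1}-p_i$ are at most $C\eps r_i^{k+1/2-m}$. These bounds are summable in $i$.

Suppose that $p_0,\dots,p_i$ have been constructed, and set $\tilde p=r_i^{-1}p_i\circ S_{r_i}$ and $\tilde u=u^0_{r_i}$. The nonconstant coefficients of $\tilde p-e\cdot v$ are at most $C\eps$, with $C$ independent of $i$. Since $\tilde u(0)=0$, we have $\tilde p(0)\le\sqrt{2\mu_i}$. If $\tilde p(0)<0$, then $\tilde p\le0$ in $Q_\lambda$, where $\lambda=\min\{|\tilde p(0)|/C,\frac12\}$. There $\tilde u\le\mu_i$, and Lemma \ref{lem:nondeg} gives $\kappa_0\lambda^2\le\mu_i$. In both cases $|\tilde p(0)|\le C\sqrt{\mu_i}$.

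Thus hypothesis (i) of Lemma \ref{lem:step} holds for $\tilde u$ and $\tilde p$ if $\eps_k$ is small. By Taylor's theorem, the rescaled data are within $C\eps^2r_i^k\le\eta\mu_i$ of $\mcP_{k-1}$, which is (ii) with $\mu_i$ in place of $\eps$. The lemma now provides $p_{i+1}$.

The polynomials $p_i$ converge to some $p\in\mcP_k$ with $p(0)=0$. Summing the coefficient bounds gives $\|p-p_i\|_{L^\infty(Q_{r_i})}\le Cr_i\mu_i$. Hence $E(p,r_i)\le C\mu_i$, and the estimate for intermediate radii follows.
\end{proof}

\section{Smoothness of the Free Boundary}\label{sec:smooth}
We first show that flat solutions are smooth. The expansions of Proposition \ref{prop:iterate} bound every derivative of $u$ near $\Gamma_u$, and the free boundary is then recovered from the level sets of $\partial_{v_n}u$.

\begin{prop}\label{prop:flat}
There is $\eps_0=\eps_0(n)>0$ with the following property. Let $u$ solve \eqref{eq:problem} in $Q_1$, with data smooth on $\overline{Q_1}$, and assume that
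$$\|u-\tfrac12(v_n)_+^2\|_{L^\infty(Q_1)}+\|(a-I,b,c,F-1)\|_{C^2(Q_1)}\le\eps_0.$$
Then $\Omega_u\cap Q_{1/2}=\{v_n>f(\xi)\}\cap Q_{1/2}$ with $f\in C^\infty$. Moreover, $u$ is smooth up to $\Gamma_u\cap Q_{1/2}$, and all points of this set are regular.
\end{prop}
\begin{proof}
\emph{Step 1: the free boundary is a graph.} Let $\delta=C\sqrt{\eps_0}$ be as in \eqref{eq:trap}, and let $z_0\in\Gamma_u\cap Q_{3/4}$. The $v_n$ coordinate of $z_0$ is at most $\delta$ in absolute value. So Proposition \ref{prop:iterate} applies to $u_{1/8}^{z_0}$, with $k=1$, initial vector $e_n$, and $\eps=C\sqrt{\eps_0}$. We obtain $e=e(z_0)$ with $|e-e_n|\le C\eps$ such that, with $E$ formed after translating $z_0$ to the origin,
\begin{equation}\label{eq:first}
E(e\cdot v,r)\le C\eps r^{1/2}\qquad\text{for }r\le\tfrac18.
\end{equation}
In particular, $z_0$ is regular.

Let $0<d\le\frac1{16}$. The cylinder $Q_{d/4}((0,0,de_n))$ lies in $Q_{2d}\cap\{e\cdot v\ge d/2\}$. For small $\eps_0$, \eqref{eq:first} therefore gives
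\begin{equation}\label{eq:positive}
Q_{d/4}(z_d)\subset\Omega_u,\qquad\text{where }z_d=(t_0,x_0,v_0+de_n).
\end{equation}

Let $D$ be the projection of $Q_{1/2}$ to the $\xi$ variables. For $\xi\in D$, the segment $\{\xi\}\times[-\delta,\delta]$ meets $\Gamma_u$ by \eqref{eq:trap}. By \eqref{eq:positive} it does so only once, say at $v_n=f(\xi)$. Hence $u(\xi,v_n)>0$ exactly when $v_n>f(\xi)$. Since $\Gamma_u$ is closed, $f$ is continuous.

\emph{Step 2: all derivatives of $u$ are bounded.} From now on constants may depend on higher derivatives of the data, but not on $z_0$. Fix $k$. The data of $u_r^{z_0}$ differ from $(a(z_0),0,0,F(z_0))$ by $O(r)$ in $C^{k+1}$. By \eqref{eq:first}, Proposition \ref{prop:iterate} applies to $u_{r_k}^{z_0}$ for some $r_k>0$ independent of $z_0$. Translate $z_0$ to the origin. We obtain $p\in\mcP_k$ with bounded coefficients such that, in $Q_{r_k}$,
$$|u-\tfrac12p_+^2|\le C\|z\|^{k+3/2},\qquad|R|\le C\|z\|^{k-1/2},\qquad\text{where }R=F-\mcA(\tfrac12p^2).$$
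Comparison with \eqref{eq:first} shows that $p=e\cdot v+O(\|z\|^2)$. Hence there is $d_k>0$ such that, for $d\le d_k$, both $u$ and $p$ are positive in $Q_{d/4}((0,0,de_n))$. There $W=u-\frac12p^2$ solves $\mcA W=R$.

The function $R$ has bounded derivatives of every order, and its Taylor coefficients of kinetic degree less than $k$ vanish. So $d^{-k}R\circ S_d$ is bounded in every $C^j(Q_2)$, uniformly in $d$. Applying Theorem \ref{thm:interior} to $d^{-k-3/2}W\circ S_d$ in $Q_{1/4}((0,0,e_n))$ gives
\begin{equation}\label{eq:derivs}
|\partial_t^i\partial_x^\beta\partial_v^\gamma W(0,0,de_n)|\le Cd^{\,k+3/2-2i-3|\beta|-|\gamma|}.
\end{equation}
Taking $k=3m$, we see that all derivatives of $u$ of order at most $m$ are bounded at $z_d$ for $d\le d_k$. For $d_k<d\le\frac1{16}$ the same follows from \eqref{eq:positive} and Theorem \ref{thm:interior}. Thus every derivative of $u$ is bounded on $\{\xi\in D,\ 0<v_n-f(\xi)\le\frac1{16}\}$.

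Taking $k=1$ in \eqref{eq:derivs}, we also find $d_0\in(0,\frac1{16})$ such that
$$|\partial_{v_n}u(z_d)|\le Cd,\qquad\tfrac12\le\partial_{v_n}^2u(z_d)\le2\qquad\text{for }0<d\le d_0.$$

\emph{Step 3: the graph is smooth.} For $\xi\in D$ and $0<y<d_0/2$, there is a unique $V(\xi,y)\in(f(\xi),f(\xi)+d_0)$ such that
\begin{equation}\label{eq:V}
\partial_{v_n}u(\xi,V(\xi,y))=y.
\end{equation}
It satisfies $|V-f|\le2y$. By the implicit function theorem and Step 2, $V$ is smooth and each of its derivatives is bounded on the convex set $D\times(0,d_0/2)$. Hence $V$ extends smoothly to $y=0$, and $f=V(\cdot,0)$ is smooth. Since $\Omega_u$ now has a smooth boundary, Step 2 shows that $u$ is smooth up to it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
By Section \ref{sec:kinetic}, we may assume that $z_0=0$, $a(0)=I$ and $F(0)=1$. The half-space blow-up solves the model problem, so after a rotation it is $\frac12(v_n)_+^2$. For a suitable small $r$, the function $u^0_r$ satisfies the hypothesis of Proposition \ref{prop:flat} with $\eps_0/2$. By continuity, its translate by $(\tau,0,0)$ satisfies the hypothesis with $\eps_0$ for some small $\tau>0$. The cylinder $Q_{1/2}((\tau,0,0))$ is a full neighborhood of the origin, and the conclusion holds there.

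In the original variables, $\Gamma_u$ is near $z_0$ a smooth hypersurface whose normal has a nonzero $v$ component. It is therefore a graph in the direction $v_n$ after a rotation.
\end{proof}

We turn to Theorem \ref{thm:thick}, which rests on the classification of global solutions. As in \cite[Section 5]{Bow}, this reduces to the parabolic case.

\begin{lem}\label{lem:global}
Let $U$ solve the model problem in $\{t\le0\}$, with $0\in\Gamma_U$ and $U\le C\|z\|^2$. Then either $U=mt+Av\cdot v$, or the origin is a regular point of $U$.
\end{lem}
\begin{proof}
Applying \eqref{eq:bowman} to $U^0_R$ gives $|\nabla_xU|\le C/R$ in $Q_{R/2}$. So $U$ is independent of $x$ and solves the parabolic obstacle problem.

We use the following facts from \cite{CPS}. The Weiss energy of $U$ is nondecreasing in the radius, and it is constant only if $U$ is homogeneous of degree two. The limits of $U^0_r$ as $r\to0$ and as $r\to\infty$ are homogeneous. A nonzero homogeneous solution is either a half-space solution, of energy $\omega>0$, or a polynomial $mt+Av\cdot v$, of energy $2\omega$.

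If the origin is not regular, the energy tends to $2\omega$ as $r\to0$, and its limit as $r\to\infty$ is at most $2\omega$. It is therefore constant, and $U$ is a polynomial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:thick}]
Let $u_j$ and $z_j$ satisfy the hypotheses of the theorem, let $r_j\to0$, and put $U_j=(u_j)_{r_j}^{z_j}$. By \eqref{eq:growth} and \eqref{eq:intlip}, a subsequence converges locally uniformly to a solution $U\le C\|z\|^2$ with constant data $(\bar a,0,0,\bar F)$. By Lemma \ref{lem:nondeg}, $0\in\Gamma_U$.

Suppose that $U$ is not of the form $mt+Av\cdot v$. After a fixed linear change of variables and multiplication by a constant, Lemma \ref{lem:global} shows that some dilate of $U$ is within $\eps_0/2$ of $\frac12(v_n)_+^2$ in $Q_1$. Proposition \ref{prop:flat} then applies to the same dilate of $U_j$ for large $j$. Hence there is $\kappa_1>0$ such that, for large $j$,
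\begin{equation}\label{eq:good}
\Gamma_{U_j}\cap Q_{\kappa_1}\text{ is a smooth hypersurface consisting of regular points.}
\end{equation}
Taking $u_j=u$ and $z_j=z_0$ proves (a).

Suppose that (b) fails for $\kappa=1/j$, with counterexamples $u_j,z_j$ and $r_j\le1/j$. Then \eqref{eq:good} cannot hold, so $U=mt+Av\cdot v$. Since $U$ is nonnegative and nonzero, the zero set of $U$ at $t=-1$ lies over a hyperplane in the $v$ variables. By uniform convergence on $\overline{Q_1}$, we get $\delta_{r_j}(u_j,z_j)=\delta_1(U_j,0)\to0$. This contradicts $\delta_{r_j}(u_j,z_j)\ge\sigma$.
\end{proof}

\section{Gevrey Regularity}\label{sec:gevrey}
From now on $\mcA=\mcL$. We shall estimate derivatives of order $m$ on cylinders of radius $r$, where one more derivative in $x$ costs a factor $r^{-3}$. The cylinders must have width $O(1/m)$ in the directions tangent to $\Gamma_u$. When $n\ge2$, these directions include $v'$, so $r\approx1/m$ and the cost is $m^3$. When $n=1$, the tangential width is only $r^2$, and the limit is set by interior regularity.

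We use freely that $G^s$ is closed under products, composition and the implicit function theorem \cite{Kom}.

\begin{lem}\label{lem:interiorG}
Let $s\ge2$. If $\mcL h\in G^s$ in an open set, then $h\in G^s$ there.
\end{lem}
\begin{proof}
Kolmogorov's fundamental solution $\mathcal K$ is locally integrable and vanishes for $t\le0$. For $t>0$ it is
$$\mathcal K=C_nt^{-2n}\exp\big(-t^{-1}q(v,x/t)\big),\qquad q(v,X)=|v|^2-3v\cdot X+3|X|^2.$$
The form $q$ is positive definite. Let $0<t\le1$, and let $(x,v)$ range over a compact set not containing the origin. For small $\kappa$, the exponent has real part at most $-\kappa/t$ on the complex polydisc of radius $\kappa t$ about $(t,x,v)$. Cauchy's estimates give
$$|\partial^\alpha\mathcal K|\le C^{|\alpha|+1}|\alpha|!\,t^{-|\alpha|-2n}e^{-\kappa/t}\le C_1^{|\alpha|+1}(|\alpha|!)^2.$$
Thus $\mathcal K\in G^2$ away from the origin.

Let $\chi\in G^s$ be a cutoff equal to $1$ near a given point. Then
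$$\chi h(z)=-\int\mathcal K(\zeta)\,(\chi\mcL h)(z\circ\zeta^{-1})\,d\zeta-\int\mathcal K(\zeta^{-1}\circ z)\,\big([\mcL,\chi]h\big)(\zeta)\,d\zeta.$$
The maps $z\mapsto z\circ\zeta^{-1}$ and $z\mapsto\zeta^{-1}\circ z$ are affine. So the first integral is $G^s$, and the second is $G^2$ near the given point.
\end{proof}

The nonlinear terms are handled by the following pointwise estimate.

\begin{lem}\label{lem:compose}
Let $s\ge2$, $K\ge1$, $N\ge2\cdot12^{s-1}K^2$ and $|\alpha|=m\ge2$. Suppose that smooth maps $G$ and $\mcZ$ satisfy, at a given point,
$$|D^lG(\mcZ)|\le K^l(l!)^s\quad(l\ge1),\qquad|\partial^\beta\mcZ|\le KN^{j-1}((j-1)!)^s\quad(1\le|\beta|=j\le m-1).$$
Then, at that point,
$$\big|\partial^\alpha[G(\mcZ)]-DG(\mcZ)\partial^\alpha\mcZ\big|\le C(K,s)\,mN^{m-2}((m-2)!)^s.$$
\end{lem}
\begin{proof}
By Fa\`a di Bruno's formula, the left side is at most
$$m!\sum_{l=2}^mK^{2l}N^{m-l}(l!)^{s-1}\sum_{\substack{j_1+\dots+j_l=m\\ j_i\ge1}}\ \prod_{i=1}^l\frac{((j_i-1)!)^{s-1}}{j_i}.$$
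We have $\prod j_i\ge m-l+1\ge m/l$. Iterating the inequality $\sum_{i=0}^Ji!(J-i)!\le3J!$ gives $\sum\prod(j_i-1)!\le3^l(m-l)!$. Since $s-1\ge1$, the inner sum is at most $\frac lm(3^l(m-l)!)^{s-1}$. Finally, $l!(m-l)!\le4^l(m-2)!$ for $2\le l\le m$. The whole expression is therefore at most
$$(m-1)!\,((m-2)!)^{s-1}N^{m-2}\sum_{l\ge2}l\,(12^{s-1}K^2)^lN^{2-l},$$
and the last sum is bounded in terms of $K$ and $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gevrey}(a)]
It suffices to work near an arbitrary regular point, which we place at the origin.

\emph{Step 1: the Legendre transform.} Let $V$ be defined by \eqref{eq:V}. For small $R\le1$ and $y_0>0$, it is smooth on a neighborhood of $\overline{B_R}\times[0,y_0]$ in $\{y\ge0\}$, and $V_y$ lies between positive constants. Put
$$\Phi(\xi,y)=(\xi,V(\xi,y)),\qquad w=yV-u\circ\Phi.$$
Then $w_y=V$ and $\nabla_\xi w=-(\nabla_\xi u)\circ\Phi$. On $\{y=0\}$ we have $w=0$ and $w_y=f$. By Lemma \ref{lem:interiorG}, $w\in G^s$ for $y>0$.

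Write $\nabla'=\nabla_{v'}$, $\Delta'=\Delta_{v'}$ and $J=1+|\nabla'w_y|^2$. When $n=1$, all terms involving primed variables are absent. Since
$$u_{v_nv_n}=\frac1{w_{yy}},\qquad\nabla'u_{v_n}=-\frac{\nabla'w_y}{w_{yy}},\qquad\Delta'u=-\Delta'w+\frac{|\nabla'w_y|^2}{w_{yy}},$$
the equation $\mcL u=F$ becomes
\begin{equation}\label{eq:legendre}
w_{yy}=\frac{J}{F(\xi,w_y)+\Delta'w-w_t-v'\cdot\nabla_{x'}w-w_yw_{x_n}}=:G(\mcZ),
\end{equation}
where $\mcZ=(\xi,w_y,w_t,\nabla_xw,\nabla'w_y,\Delta'w)$. The denominator equals $J/w_{yy}$ and is bounded below. So $G$ is of class $G^s$ near the compact range of $\mcZ$.

For a function $H(\xi,y)$, define $LH=(\mcL(H\circ\Phi^{-1}))\circ\Phi$. The chain rule and the identity $\mcL u_{v_n}=F_{v_n}+u_{x_n}$ give
$$LH=\frac{J}{w_{yy}^2}H_{yy}-\frac{2\nabla'w_y\cdot\nabla'H_y}{w_{yy}}+\Delta'H-H_t-v'\cdot\nabla_{x'}H-w_yH_{x_n}+(F_{v_n}-w_{x_n})H_y.$$
This is $J/w_{yy}^2$ times the linearization of $w_{yy}-G(\mcZ)$. In what follows, $\partial^\alpha$ denotes a derivative in $\xi$ only. Differentiating \eqref{eq:legendre}, we get for $|\alpha|\ge2$
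\begin{equation}\label{eq:diffeq}
L\partial^\alpha w=\frac J{w_{yy}^2}\Big(\partial^\alpha[G(\mcZ)]-DG(\mcZ)\partial^\alpha\mcZ\Big),\qquad\partial^\alpha w=0\ \text{ on }\{y=0\}.
\end{equation}

\emph{Step 2: the linear estimate.} Let $\varrho(\xi)=R-|\xi|$ and $\nabla=(\nabla',\partial_y)$. Let $\theta>0$ be small. Consider a point $Z=(\xi,y)$ with $|\xi|<R$ and $0<y\le y_0/2$, and a radius $r\le\theta\varrho(\xi)$. The set
$$\mathcal B_r(Z)=\Phi^{-1}\big(Q_r(\Phi(Z))\cap\overline{\Omega_u}\big)$$
lies in $B_R\times[0,y_0]$. On this set $\xi$ varies by at most $Cr$. If $n=1$, then $\xi=(t,x)$ varies by at most $Cr^2$.

Let $\mathbf e$ be a coordinate vector in the $\xi$ variables, and let $0\le\lambda\le(\theta r)^3$. Then $\Phi(Z-\lambda\mathbf e)\in Q_{C\theta r}(\Phi(Z))$. Let $H$ be smooth and vanish on $\{y=0\}$. We extend $H\circ\Phi^{-1}$ by zero and apply Lemma \ref{lem:lip}, rescaled to $Q_r(\Phi(Z))$, with $d$ the rescaling of $r^{-1}(v_n-f(\xi))$. This gives
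\begin{equation}\label{eq:lin}
r|\nabla H(Z)|+\theta^{-1}|H(Z)-H(Z-\lambda\mathbf e)|\le C\sup_{\mathcal B_r(Z)}\big(|H|+r^2|LH|\big).
\end{equation}
Here and below, $C$ and $K$ may depend on $u$, $F$ and $s$. They do not depend on $\theta$, or on the parameters $m,M,N$ introduced next.

\emph{Step 3: the majorants.} For $N\ge1$ and $m\ge2$, define the following functions of $\xi$:
$$X_m=\Big(\frac N{\varrho^3}\Big)^{m-2}((m-2)!)^s,\qquad r_m=\frac{\theta\varrho}{m^{s_n/3}},\qquad W_m=\begin{cases}X_m,&n=1,\\ \theta r_mX_m,&n\ge2.\end{cases}$$
In both cases,
\begin{equation}\label{eq:weights}
r_m^2\,mX_m\le W_m\le X_m.
\end{equation}
For $m\ge3$, consider the statement
\begin{equation}\tag{$H_m$}
|\partial^\alpha w|\le W_m\quad\text{and}\quad|\nabla\partial^\alpha w|\le\frac{W_m}{\theta r_m}\qquad\text{in }B_R\times[0,y_0],\text{ for all }|\alpha|=m.
\end{equation}
Both right-hand sides are at least $\theta^2m^{-1}N^{m-2}((m-2)!)^s$. Since $w$ is smooth, for each $M$ the statements $(H_3),\dots,(H_M)$ hold when $N$ is large enough.

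We claim that there are $\theta$ and $N_0$, independent of $M$, with the following property:
\begin{quote}
If $N\ge N_0$ and $(H_3),\dots,(H_M)$ hold, then they hold with their right-hand sides halved.
\end{quote}
The right-hand sides are proportional to $N^{m-2}$. So the claim allows us to replace $N$ by $\max\{N_0,2^{-1/M}N\}$. Repeating this shows that every $(H_m)$ holds with $N=N_0$. As $f=w_y(\cdot,0)$, it follows that $|\partial^\alpha f|\le C_1^{m}(m!)^s$ on $B_{R/2}$ for $|\alpha|=m\ge3$, which is the desired conclusion.

\emph{Step 4: proof of the claim.} Take $N_0$ large, depending on $\theta$. The halved bounds then hold for $m=3$ because $w$ is smooth. They hold for all $m$ on $\{y\ge y_0/2\}$ because $w\in G^s$ there. It remains to treat $4\le m\le M$ and $0<y\le y_0/2$.

We first check that
\begin{equation}\label{eq:Zbound}
|\partial^\beta\mcZ|\le KX_{j+1}\qquad\text{for }1\le|\beta|=j\le m-1.
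\end{equation}
For $j=1$ this is the smoothness of $w$. Let $j\ge2$. The derivatives of $w_t$ and $\nabla_xw$ are bounded by $W_{j+1}\le X_{j+1}$, by the first part of $(H_{j+1})$. The entries $\nabla'w_y$ and $\Delta'w$ occur only for $n\ge2$. Their derivatives are bounded by a multiple of $W_{j+1}/(\theta r_{j+1})=X_{j+1}$, by the second part of $(H_{j+1})$. Finally, $\partial^\beta w_y$ is bounded by a constant if $j=2$, and by $W_j/(\theta r_j)\le X_{j+1}$ if $j\ge3$, provided $N\ge\theta^{-2}$. This proves \eqref{eq:Zbound}.

Let $|\alpha|=m$ and $H=\partial^\alpha w$. We apply Lemma \ref{lem:compose} at each point, with $N/\varrho^3$ in place of $N$. By \eqref{eq:diffeq} and \eqref{eq:Zbound},
$$|LH|\le CmX_m.$$
Fix $Z$ and put $r=r_m(Z)$. By Step 2 and the choice of $s_n$, the function $\varrho$ varies on $\mathcal B_r(Z)$ by at most $C\theta\varrho(Z)/m$. Hence $X_m$, $W_m$ and $W_{m-1}$ vary there by bounded factors. From now on we evaluate them at $Z$. By $(H_m)$ and \eqref{eq:weights}, the right side of \eqref{eq:lin} is at most $CW_m$. Therefore
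\begin{equation}\label{eq:gain1}
|\nabla H(Z)|\le C\theta\,\frac{W_m}{\theta r_m}.
\end{equation}

Next write $H=\partial_{\mathbf e}\partial^\beta w$ with $|\beta|=m-1$, and let $\lambda=(\theta r)^3$. By the mean value theorem and $(H_{m-1})$, we have $|H|\le C\lambda^{-1}W_{m-1}$ at some point of the segment from $Z-\lambda\mathbf e$ to $Z$. By \eqref{eq:lin}, $H$ differs from $H(Z)$ on this segment by at most $C\theta W_m$. Moreover,
$$\lambda^{-1}=\frac{m^{s_n}}{\theta^6\varrho^3},\qquad\frac{W_{m-1}}{W_m}\le\frac{2\varrho^3}{N(m-2)^s}.$$
Since $s\ge s_n$, we conclude that
\begin{equation}\label{eq:gain2}
|H(Z)|\le C\Big(\theta+\frac1{\theta^6N}\Big)W_m.
\end{equation}
Choosing first $\theta$ small and then $N_0$ large, \eqref{eq:gain1} and \eqref{eq:gain2} prove the claim.
\end{proof}

\section{Optimality of the Gevrey Index}\label{sec:sharp}
We construct solutions whose free boundary is exactly flat up to some value of a time-like variable, and then moves too quickly to belong to a smaller Gevrey class. For $n=1$ this variable is $t$. For $n\ge2$ it is $x_n$. Heuristically, a disturbance can travel a unit distance in $v_1$ within the layer $0<v_n<\delta$, losing a factor $e^{-C/\delta}$, while $x_n$ advances by only about $\delta^2$.

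\begin{prop}\label{prop:example}
Let $\tau=t$ if $n=1$, and $\tau=x_n$ if $n\ge2$. There is a solution of the model problem near the origin, with blow-up $\frac12(v_n)_+^2$ there, whose free boundary $\{v_n=f\}$ has the following property. The restriction $f_0(\tau)$ of $f$ to the $\tau$ axis satisfies
$$f_0(\tau)=0\quad\text{for }\tau\le0,\qquad f_0(\tau)\ge\exp\big(-C\tau^{-1/(s_n-1)}\big)\quad\text{for small }\tau>0.$$
\end{prop}
\begin{proof}
Put $u_0=\frac12(v_n)_+^2$ and $\underline u=\frac12(v_n-\tau_+)_+^2$. For $\lambda\ge2$, let $g(\omega)=(e^{\lambda\omega}-1)_+^2$. This function is locally $C^{1,1}$, and
\begin{equation}\label{eq:g}
g\le e^{2\lambda\omega},\qquad(g')^2=4\lambda^2e^{2\lambda\omega}g,\qquad g''-2g'\ge2\lambda^2g.
\end{equation}
For small $\delta>0$ we write $\kappa=e^{-7\lambda/\delta}$. Then $\kappa e^{2\lambda\omega}\le e^{-\lambda/\delta}$ whenever $\omega\le3/\delta$.

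\emph{The case $n\ge2$.} We use only the variables $(\tau,v_1,v_n)\in(-1,1)\times B_2$, where $B_2\subset\R^2$. For $\nu>0$, the operator
$$P_\nu=\partial_{v_1}^2+\partial_{v_n}^2-(|v_n|+\nu)\partial_\tau$$
is uniformly parabolic. By the classical theory \cite[Chapter 1]{Fr2}, there is a solution $u^\nu\ge0$ of $P_\nu u^\nu=\chi_{\{u^\nu>0\}}$ equal to $\underline u$ on the parabolic boundary, and it obeys the comparison principle. We have $P_\nu\underline u\ge1$ where $\underline u>0$, and $P_\nu u_0\le1$. Hence $\underline u\le u^\nu\le u_0$.

In particular, $u^\nu=0$ for $v_n\le0$, so $|v_n|$ may be replaced by $v_n$ in the equation. Thus $u^\nu(x_n+\nu t,v_1,v_n)$ solves the model problem. By \eqref{eq:intlip}, a subsequence converges near the origin as $\nu\to0$. The limit $u$ solves the model problem and satisfies
\begin{equation}\label{eq:sandwich}
\underline u\le u\le u_0.
\end{equation}
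Since $u_0-\underline u\le|v_n||\tau|=o(\|z\|^2)$, the blow-up at the origin is $u_0$. Theorem \ref{thm:smooth} provides the graph $f$, and \eqref{eq:sandwich} shows that $f=0$ for $\tau\le0$.

For the lower bound we construct a supersolution. Let $\zeta(y)=(1-y)^2(1+3y)$ on $[0,1]$, with $\zeta=0$ for $y\ge1$ and $\zeta=1$ for $y\le0$. On $[0,1]$, the function $2\zeta'+y\zeta''$ equals $2$ at $y=0$ and $8$ at $y=1$, while $y\zeta>0$ in between. We can therefore fix $\lambda\ge2$ so that
\begin{equation}\label{eq:zeta}
2\zeta'+y\zeta''+2\lambda^2y\zeta\ge1\qquad\text{on }[0,1].
\end{equation}
On $\{\tau\le4\delta^2\}$, define
$$y=\frac{v_n}\delta,\qquad\omega=\frac{\tau-\delta^2}{\delta^3}+\frac{v_1-2}\delta,\qquad\psi=\kappa\delta\,\zeta(y)g(\omega),\qquad p=v_n-\psi.$$
Here $\omega\le3/\delta$. Also $\psi=0$ for $\tau\le\delta^2$, and $0\le\psi\le\delta^2$ for small $\delta$. So $\psi\le\tau_+$, and the $C^{1,1}$ function $\overline u=\frac12p_+^2$ lies above $\underline u$.

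We claim that $P_\nu\overline u\le1$ almost everywhere when $\nu\le\delta$. It suffices to consider points with $p>0$ and $0<y<1$. At such points
$$1-P_\nu\overline u=2\psi_{v_n}+pP_\nu\psi-|\nabla_v\psi|^2.$$
By \eqref{eq:g},
$$P_\nu\psi=\frac\kappa\delta\Big(\zeta''g+\zeta g''-\Big(y+\frac\nu\delta\Big)\zeta g'\Big)\ge\frac\kappa\delta(\zeta''+2\lambda^2\zeta)g,\qquad|\nabla_v\psi|^2\le C\kappa^2e^{2\lambda\omega}g.$$
Moreover $\psi_{v_n}=\kappa\zeta'g$ and $p/\delta=y-\kappa\zeta g$. Using \eqref{eq:zeta}, we obtain for small $\delta$
$$1-P_\nu\overline u\ge\kappa g\big(2\zeta'+y\zeta''+2\lambda^2y\zeta-C\kappa e^{2\lambda\omega}\big)\ge\kappa g\big(1-Ce^{-\lambda/\delta}\big)\ge0.$$
This proves the claim.

By comparison, $u^\nu\le\overline u$ on $\{\tau\le4\delta^2\}$ for $\nu\le\delta$, and so $u\le\overline u$ there. At the point $(\tau,v_1,v_n)=(4\delta^2,0,\kappa\delta)$ we have $\omega=1/\delta$, $g\ge1$ and $\zeta\ge1$. Hence $p\le0$ and $u=0$ at that point. Thus
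$$f_0(4\delta^2)\ge\kappa\delta=\delta e^{-7\lambda/\delta},$$
which is the required bound.

\emph{The case $n=1$.} Let $u(t,v)\ge0$ solve $u_{vv}-u_t=\chi_{\{u>0\}}$ in $(-1,1)\times(-2,2)$, with boundary values $\underline u$. As before, \eqref{eq:sandwich} holds, the origin is regular, and $f=0$ for $t\le0$. Take $\lambda=2$, and on $\{t\le4\delta\}$ set
$$\omega=\frac{t-\delta}{\delta^2}+\frac{v-2}\delta\le\frac3\delta,\qquad\psi=\kappa\delta\,g(\omega),\qquad p=v-\psi.$$
For small $\delta$ we have $0\le\psi\le t_+$, $0\le\psi_v\le1$ and $\psi_{vv}-\psi_t\ge0$. Hence $\overline u=\frac12p_+^2$ lies above $\underline u$, and on $\{p>0\}$
$$\overline u_{vv}-\overline u_t=(1-\psi_v)^2-p(\psi_{vv}-\psi_t)\le1.$$
So $u\le\overline u$. At $(t,v)=(4\delta,\kappa\delta)$ we have $\omega\ge1/\delta$ and $p\le0$. This gives $f_0(4\delta)\ge\delta e^{-14/\delta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gevrey}(b)]
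Take the solution of Proposition \ref{prop:example}. Suppose that its free boundary is of class $G^s$ near the origin for some $s<s_n$. We may assume $s>1$. Then $f_0\in G^s$, and all derivatives of $f_0$ vanish at $0$. Taylor's theorem gives
$$f_0(\tau)\le C^{m+1}(m!)^{s-1}\tau^m\qquad\text{for every }m\text{ and all small }\tau>0.$$
Choose $m$ to be the integer part of $(eC\tau)^{-1/(s-1)}$. Then $f_0(\tau)\le Ce^{-m}\le C_1\exp(-\kappa\tau^{-1/(s-1)})$ for some $\kappa>0$. Since $1/(s-1)>1/(s_n-1)$, this contradicts Proposition \ref{prop:example} as $\tau\to0$.
\end{proof}

\end{document}
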